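# Satisfiable Max-k-CSP is NP-hard to approximate within O(k/2^k)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge5$ it is NP-hard to distinguish satisfiable instances of Boolean Max-$k$-CSP from instances of value less than $6k/2^k$. When $k$ is a power of two, the bound is $4k/2^k+\varepsilon$. This matches Trevisan's $(k+1)/2^k$ algorithm up to a constant factor. The best previous unconditional bound was Huang's $2^{\tilde O(k^{1/3})}/2^k$. We also show that almost all Boolean predicates are approximation resistant on satisfiable instances. The main tool is a $k$-query version of the nested-subgroup argument that Bhangale and Khot used for satisfiable linear equations over non-abelian groups.

## 1. Introduction

Given a satisfiable system of Boolean constraints of arity $k$, what fraction can be satisfied in polynomial time? In the language of PCPs, how small can the soundness of a nonadaptive $k$-bit verifier with perfect completeness be?

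### Previous results

Without perfect completeness the answer is $\Theta(k/2^k)$, by the algorithm of Charikar, Makarychev and Makarychev [CMM] and the hardness theorem of Chan [Ch]. Chan's constraints are linear, so their satisfiable instances are solved by Gaussian elimination.

On satisfiable instances, Trevisan's algorithm [Tr] satisfies a $(k+1)/2^k$ fraction of the constraints. Håstad and Khot [HK] proved hardness at $2^{O(\sqrt k)}/2^k$. Huang [Hu] improved this to $2^{\tilde O(k^{1/3})}/2^k$, which to our knowledge is the best previous unconditional bound.

Stronger bounds were known only for dictatorship tests or under conjectures.

- Tamaki and Yoshida [TY] and Bhangale, Khot and Thiruvenkatachari [BKT] gave dictatorship tests with perfect completeness and soundness $(2k+3)/2^k$ and $(2k+1)/2^k$ respectively, for infinitely many $k$.
- The latter test gives hardness under the Rich 2-to-1 Conjecture with perfect completeness [BKLM].
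- Brakensiek and Guruswami [BG] obtained $\mathrm{poly}(k)/2^k$ under their V Label Cover conjecture.

The recent theorems on 4-to-1 games [FMW] and 2-to-1 games [OA] with perfect completeness do not assert richness, and we do not use them.

### Results

Let $\mathbb F=\mathbb F_q$. An *instance* is a multiset of constraints. Each constraint consists of $k$ distinct variables $u_1,\dots,u_k$ and shifts $\beta_1,\dots,\beta_k\in\mathbb F$. Under an assignment $f$, its *answer vector* is $(f(u_a)+\beta_a)_{a\in[k]}$. For $q=2$ the shifts are negations.

A predicate $P\subseteq\mathbb F^k$ accepts a constraint if its answer vector lies in $P$. It is *approximation resistant on satisfiable instances* if, for every $\varepsilon>0$, it is NP-hard to distinguish value $1$ from value at most $|P|/q^k+\varepsilon$.

A subspace of $\mathbb F^k$ is *pairwise independent* if its projection to every two coordinates is all of $\mathbb F^2$. Write $\mathbf 1=(1,\dots,1)$, and let $\mathbf e_1,\dots,\mathbf e_k$ be the standard basis.

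**Theorem 1.** Let $k\ge3$, and suppose that $P\subseteq\mathbb F^k$ satisfies:

- (a) $P+\beta\mathbf 1=P$ for all $\beta\in\mathbb F$;
- (b) $P$ contains a coset of a pairwise independent subspace;
- (c) for each $a\in[k]$, $P$ contains a line $\zeta^a+\mathbb F\mathbf e_a$.

Then for every $\varepsilon>0$ there is a deterministic polynomial-time reduction from 3SAT to instances such that:

- if the formula is satisfiable, some assignment puts every answer vector in $P$;
- otherwise, under every assignment, the answer vector of a random constraint is within total variation distance $\varepsilon$ of uniform on $\mathbb F^k$.

In particular, every nontrivial predicate containing $P$ is approximation resistant on satisfiable instances.

**Corollary 2.** For $k\ge5$ and $\varepsilon>0$, it is NP-hard to distinguish satisfiable instances of Boolean Max-$k$-CSP from instances of value at most
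$$\frac{2^{\lceil\log_2k\rceil+1}+2k}{2^k}+\varepsilon .$$
The numerator is less than $6k$, and it equals $4k$ when $k$ is a power of two. Over an alphabet of prime-power size $q$, the same holds with the bound $2kq^2/q^k$, whenever this is less than $1$.

Thus, if $\mathrm P\neq\mathrm{NP}$, the approximation threshold of satisfiable Boolean Max-$k$-CSP is $\Theta(k/2^k)$. We do not determine the leading constant.

**Corollary 3.** All but a $2^{-k+O(\log^2k)}$ fraction of the predicates $P\subseteq\{0,1\}^k$ are approximation resistant on satisfiable instances.

Håstad [H2] proved that a random predicate is approximation resistant on *almost* satisfiable instances, by a reduction from Unique Games.

### Method and credits

Bhangale and Khot [BK] analyze a noiseless three-query test as follows. Along a path in layered Label Cover, the tables lifted from later layers form a decreasing chain of subgroups. The first table has only bounded Fourier mass to distribute. If it correlates with low-complexity functions on many later layers, then two of *those* functions must overlap, and the overlap gives labels. The first table itself is never decoded.

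Section 3 extends this idea to $k$ queries. Only the function on the projected side needs bounded total influence, and the other $k-1$ functions can be arbitrary. The proof uses repeated Cauchy–Schwarz in the style of Gowers, and an influence estimate in the spirit of Samorodnitsky and Trevisan [ST].

As in Chan's direct sum [Ch], our verifier adds up $k$ linear tests, one in which each query is the projected one. Linear tests must be perturbed. To stay inside a predicate of size $O(k)$, a perturbation has to switch off all $k$ tests at once. We arrange this by placing Label Cover instances on a tree and indexing tables by the labels along root-to-leaf branches. (A tree of source questions, with different function spaces, also appears in [OA].)

The perturbation at one level is too rare to help decode that level, but it suffices for the levels above. As a result, each level is sensitive to only one band of Fourier degrees, and a random level sees little Fourier mass. The perturbation is modeled on [TY, BKT]. Choosing its strength from many scales is an idea of Håstad [H1], also used in [BKT].

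Our only external inputs are the PCP theorem and parallel repetition.

## 2. Preliminaries

A complex function is *bounded* if its modulus is at most $1$. Norms are $L^2$ norms under the uniform measure.

Let $W$ be a finite abelian group and $I$ a finite set. For a character $\chi$ of $W^I$, let $d(\chi)$ be the number of coordinates on which it is nontrivial. The noise operator $T_\eta$ resamples each coordinate independently with probability $\eta$. It preserves boundedness and multiplies $\hat g(\chi)$ by $(1-\eta)^{d(\chi)}$, where $0^0=1$. For $0<\eta\le1$,
$$d(1-\eta)^d\le1/\eta,\qquad 1-(1-\eta)^d\le\eta d. \tag{1}$$
Put $\mathrm{Inf}_p(g)=\sum_{\chi:\chi_p\ne1}|\hat g(\chi)|^2$. For bounded $g$, (1) gives
$$\sum_{p\in I}\mathrm{Inf}_p(T_\eta g)\le1/\eta. \tag{2}$$
This remains true if $g$ has further coordinates outside $I$ that are not resampled.

We use the layered Label Cover of [DGKR], in the path form used in [BK].

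**Lemma 4.** For every $L\geq 1$ and $\delta>0$ there are a constant $R$ and a polynomial-time reduction from 3SAT that outputs:

- disjoint vertex sets $\mathcal V_0,\dots,\mathcal V_L$;
- alphabets $\Sigma_0,\dots,\Sigma_L$ of size at most $R$;
- a nonempty multiset of *paths*, each consisting of vertices $v_t\in\mathcal V_t$ and surjections $\pi_{r,t}:\Sigma_r\to\Sigma_t$ for $r<t$, with $\pi_{t,t'}\circ\pi_{r,t}=\pi_{r,t'}$.

If the formula is satisfiable, some labeling $\ell$ has $\pi_{r,t}(\ell(v_r))=\ell(v_t)$ on all paths and for all $r<t$. Otherwise the instance is *$\delta$-sound*: for every labeling and every $r<t$, this equation holds on at most a $\delta$ fraction of the paths.

*Proof.* Apply the PCP theorem [AS, ALMSS] and parallel repetition [Ra] to the clause–variable game. This gives Label Cover with perfect completeness, soundness $\delta$, constant-size alphabets, and a surjection $\pi_e:\Sigma\to\Sigma'$ on each edge $e=(u,u')$.

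A path is an $L$-tuple of edges $(u_l,u'_l)$. Set $v_t=(u'_1,\dots,u'_t,u_{t+1},\dots,u_L)$ and $\Sigma_t=(\Sigma')^t\times\Sigma^{L-t}$. The map $\pi_{r,t}$ applies the edge projections in coordinates $r+1,\dots,t$.

Completeness is clear. For soundness, fix all edges except the $t$-th. Then the $t$-th coordinates of $\ell(v_r)$ and $\ell(v_t)$ define a labeling of the original instance. ∎

## 3. The nested-subgroup argument for k queries

Fix a pairwise independent subspace $C\le\mathbb F^k$, and put $C_i=\{z\in C:z_i=0\}$. For a finite set $X$ and a table $y\in\mathbb F^{X\times\Sigma_t}$, write $y\circ\pi_{0,t}$ for its lift $(\xi,\ell)\mapsto y(\xi,\pi_{0,t}(\ell))$.

**Proposition 5.** There is a constant $c_k$, depending only on $k$, with the following property. Take a $\delta$-sound layered instance, an index $i\in[k]$, finite sets $Q\subseteq X$, and $D>0$. Suppose we are given bounded functions
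$$\varphi_{a,v}:\mathbb F^{X\times\Sigma_0}\to\mathbb C\quad(a\ne i,\ v\in\mathcal V_0),\qquad h_u:\mathbb F^{X\times\Sigma_t}\to\mathbb C\quad(t\in[L],\ u\in\mathcal V_t).$$
Assume that every $h_u$ satisfies:

- (i) averaging $h_u$ over the entries in $Q\times\Sigma_t$ gives the zero function;
- (ii) $\sum_{p\in Q\times\Sigma_t}\mathrm{Inf}_p(h_u)\le D$.

Choose uniformly a path, a layer $t\in[L]$, a table $y\in\mathbb F^{X\times\Sigma_t}$, and $z\in C_i^{X\times\Sigma_0}$. Let $z_a$ be the table of $a$-th coordinates of $z$. Then
$$\Big|\mathbb E\ h_{v_t}(y)\prod_{a\ne i}\varphi_{a,v_0}(y\circ\pi_{0,t}+z_a)\Big|^{2^{k-1}}\le c_k\Big(\frac1L+\sqrt{D^3\delta}\Big).$$

We first prove two lemmas. Let $H\supseteq H_1\supseteq\dots\supseteq H_L$ be finite $\mathbb F$-vector spaces, and let $h_t:H_t\to\mathbb C$ be bounded.

Say that $\Phi:H\to\mathbb C$ has *order $m$* if
$$\Phi(y)=\mathbb E_{z\in Z}\prod_{a=1}^m\varphi_a(z+\tau_ay)$$
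for some finite vector space $Z$, linear maps $\tau_a:H\to Z$, and bounded functions $\varphi_a$. Order $0$ means $\Phi\equiv1$.

For $t_1<\dots<t_{m+1}$, choose independent uniform $y_l\in H_{t_l}$. For $\omega\subseteq[m]$ put
$$Y_\omega=y_{m+1}+\sum_{l\in\omega}y_l,\qquad t(\omega)=t_{\min(\omega\cup\{m+1\})}.$$
Then $Y_\omega$ is uniform on $H_{t(\omega)}$. With $\mathcal C$ denoting complex conjugation, define
$$\Lambda(t_1,\dots,t_{m+1})=\mathbb E\prod_{\omega\subseteq[m]}\mathcal C^{|\omega|}h_{t(\omega)}(Y_\omega).$$

**Lemma 6.** For each $m\ge1$ there are constants $a_m,b_m\geq 0$ such that, for every $\Phi$ of order $m$, the average $A=\frac1L\sum_t\mathbb E_{y\in H_t}h_t(y)\Phi(y)$ satisfies
$$|A|^{2^m}\le\frac{a_m}L+\frac{b_m}{L^{m+1}}\,\mathrm{Re}\sum_{t_1<\dots<t_{m+1}}\Lambda(t_1,\dots,t_{m+1}).$$

*Proof.* Substituting $z-\tau_my$ for $z$, we may assume $\tau_m=0$. Then
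$$A=\mathbb E_z\,\varphi_m(z)\,\frac1L\sum_tA_t(z),\qquad A_t(z)=\mathbb E_{y\in H_t}h_t(y)\prod_{a<m}\varphi_a(z+\tau_ay).$$
By Cauchy–Schwarz,
$$|A|^2\le\frac1L+\frac2{L^2}\,\mathrm{Re}\sum_{t<t'}\mathbb E_z\overline{A_t(z)}A_{t'}(z).$$
Let $y\in H_{t'}$ be the variable in $A_{t'}$. Since $H_{t'}\subseteq H_t$, we can write the variable in $A_t$ as $u+y$, with $u\in H_t$ uniform and independent of $y$. This gives
$$|A|^2\le\frac1L+2\,\mathrm{Re}\ \mathbb E_{t\in[L]}\mathbb E_{u\in H_t}A^{t,u},\qquad A^{t,u}=\frac1L\sum_{t'}\mathbb E_{y\in H_{t'}}h^{t,u}_{t'}(y)\,\Phi^u(y). \tag{3}$$
Here
$$h^{t,u}_{t'}(y)=1_{t'>t}\,\overline{h_t(u+y)}\,h_{t'}(y),$$
and $\Phi^u$ is the function of order $m-1$ built from the bounded functions $z\mapsto\overline{\varphi_a(z+\tau_au)}\varphi_a(z)$, $a<m$.

For $m=1$, (3) is the claim. For $m\ge2$, put $e=2^{m-1}$. By (3) and convexity,
$$|A|^{2e}\le4^e\big(1/L+\mathbb E_{t,u}|A^{t,u}|^e\big).$$
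Apply the induction hypothesis to each $A^{t,u}$. Consider the form $\Lambda$ of the family $h^{t,u}$ at $(t_2,\dots,t_{m+1})$. It vanishes unless $t<t_2$. If $t<t_2$, its average over $u$ is $\Lambda(t,t_2,\dots,t_{m+1})$ for the original family, with $u$ in the role of $y_1$. Averaging over $t$ finishes the proof. ∎

Now take $m=k-1$ and fix $t_1<\dots<t_k$. Let $(e_p)$ be a finite family of vectors in $H_{t_k}$. On functions on any $H_{t_l}$, define the commuting orthogonal projections
$$E_ph(y)=\mathbb E_{\beta\in\mathbb F}\,h(y+\beta e_p),\qquad\nabla_p=1-E_p.$$

**Lemma 7.** If $\big(\prod_pE_p\big)h_{t_k}=0$, then
$$|\Lambda(t_1,\dots,t_k)|\le4^k\sum_{l<k}\sum_p\|\nabla_ph_{t_k}\|\,\|\nabla_ph_{t_l}\|^2.$$

*Proof.* Order the indices $p$, and set $d_p=\nabla_p\prod_{p'<p}E_{p'}h_{t_k}$. Then
$$h_{t_k}=\sum_pd_p,\qquad E_pd_p=0,\qquad\|d_p\|\le\|\nabla_ph_{t_k}\|.$$
Fix $p$. We bound $\mathbb E\,d_p(y_k)\prod_{\omega\ne\emptyset}G_\omega$, where $G_\omega=\mathcal C^{|\omega|}h_{t(\omega)}(Y_\omega)$.

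Write $G_\omega=G^0_\omega+G^1_\omega$ according to $h=E_ph+\nabla_ph$. Both $G_\omega$ and $G_\omega^0$ are bounded. Order the nonempty sets $\omega$ and telescope twice to get
$$\prod_\omega G_\omega=\prod_\omega G^0_\omega+\sum_\omega G^1_\omega\prod_{\omega'\ne\omega}G^0_{\omega'}+\mathrm{Rem},\qquad|\mathrm{Rem}|\le\sum_{\omega<\omega'}|G^1_\omega||G^1_{\omega'}|.$$

*The terms before $\mathrm{Rem}$ contribute zero.* Given $\omega\neq\emptyset$, choose $l\in\omega$ and substitute
$$y_k\mapsto y_k+\beta e_p,\qquad y_l\mapsto y_l-\beta e_p.$$
This preserves the measure and fixes $Y_\omega$. It moves every $Y_{\omega'}$ by a multiple of $e_p$, so it fixes every $G^0_{\omega'}$. Averaging over $\beta$ replaces $d_p$ by $E_pd_p=0$.

*The remainder.* For nonempty $\omega,\omega'$, the variable $y_k$ is independent of the pair $(Y_\omega,Y_{\omega'})$. Indeed, we can add any $v\in H_{t_k}$ to $y_k$ while preserving both the measure and this pair. If $\omega$ and $\omega'$ intersect, subtract $v$ from one $y_l$ with $l$ in the intersection. Otherwise, subtract $v$ from one variable indexed by each set. Therefore
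$$\mathbb E\,|d_p(y_k)||G^1_\omega||G^1_{\omega'}|\le\|d_p\|\,\|\nabla_ph_{t(\omega)}\|\,\|\nabla_ph_{t(\omega')}\|\le\|\nabla_ph_{t_k}\|\sum_{l<k}\|\nabla_ph_{t_l}\|^2.$$
There are fewer than $4^k$ pairs $\omega,\omega'$. Summing over these pairs and over $p$ proves the lemma. ∎

*Proof of Proposition 5.* Fix a path. Let $H=\mathbb F^{X\times\Sigma_0}$, and let $H_t$ be the space of tables lifted from layer $t$. These spaces decrease with $t$. Lifting is injective, so we may regard $h_{v_t}$ as a function $h_t$ on $H_t$.

For $a\ne i$, pairwise independence gives $c^a\in C_i$ with $c^a_a=1$. Define $\tau_a:H\to C_i^{X\times\Sigma_0}$ by $(\tau_ay)(p)=y(p)c^a$. Then $y+z_a=(z+\tau_ay)_a$. Hence
$$\Phi(y)=\mathbb E_z\prod_{a\ne i}\varphi_{a,v_0}(y+z_a)$$
has order $k-1$. The expectation in the proposition is the average, over paths, of the quantity $A$ in Lemma 6. By that lemma and convexity, it suffices to show that for all $t_1<\dots<t_k$,
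$$\mathbb E_{\rm path}|\Lambda(t_1,\dots,t_k)|\le k4^k\sqrt{D^3\delta}. \tag{4}$$

Put $t=t_k$. For $p=(\xi,\ell)\in Q\times\Sigma_t$, let $e_p$ be the lift of the indicator of $p$. By (i), Lemma 7 applies, and $\|\nabla_ph_t\|^2=\mathrm{Inf}_p(h_{v_t})$.

Let $r=t_l$ with $l<k$. As a table at layer $r$, the vector $e_p$ is the indicator of $\{\xi\}\times\pi_{r,t}^{-1}(\ell)$. A character that is nontrivial on $\mathbb Fe_p$ is nontrivial on some coordinate in this set. Thus
$$\|\nabla_ph_r\|^2\le J_p:=\sum_{\ell'\in\pi_{r,t}^{-1}(\ell)}\mathrm{Inf}_{(\xi,\ell')}(h_{v_r}),\qquad\sum_pJ_p\le D.$$

Label the vertices of layers $1,\dots,L$ independently, giving $u$ the label $\ell$ with probability at least $D^{-1}\sum_{\xi\in Q}\mathrm{Inf}_{(\xi,\ell)}(h_u)$. This is possible by (ii), and the rule does not depend on the path. On a given path, the constraint between layers $r$ and $t$ holds with probability at least $D^{-2}\sum_p\mathrm{Inf}_p(h_{v_t})J_p$. Soundness therefore gives
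$$\mathbb E_{\rm path}\sum_p\mathrm{Inf}_p(h_{v_t})J_p\le D^2\delta.$$
By Cauchy–Schwarz,
$$\mathbb E_{\rm path}\sum_p\mathrm{Inf}_p(h_{v_t})^{1/2}J_p\le\sqrt{D^2\delta\cdot D}.$$
Together with Lemma 7, this proves (4). ∎

## 4. Replacing a perturbation by independent noise

The next lemma lets us analyze a test with perfect completeness as if it were a linear test with independent noise on each query.

**Lemma 8.** Let $U,\nu$ be distributions on a product $W_1\times\dots\times W_k$ of finite abelian groups, both with uniform marginals. Let $0<\theta<1$. Suppose that for each $a$ we have $\nu\ge\theta\mu_a$ pointwise, where $\mu_a$ is a distribution under which $x_a$ is uniform and independent of $(x_b)_{b\ne a}$.

Let $1/\gamma\ge2$ be an integer, and put $N=\gamma^{-2}$ and $\eta_s=(\theta\gamma^2)^s$. For $s\in[N]$ put
$$\kappa_s=\eta_s/\theta=\gamma^2\eta_{s-1},\qquad\nu_s=(1-\kappa_s)U+\kappa_s\nu.$$
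Then for every finite set $I$ and all bounded $g_a:W_a^I\to\mathbb C$,
$$\mathbb E_{s\in[N]}\Big|\mathbb E_{\nu_s^{\otimes I}}\prod_ag_a(x_a)-\mathbb E_{U^{\otimes I}}\prod_aT_{\eta_{s-1}}g_a(x_a)\Big|\le3k\gamma.$$

*Proof.* **Inserting the noise.** Fix $a$, and write $\nu_s=\eta_s\mu_a+(1-\eta_s)\nu'$. Then $\nu'$ is a distribution with uniform $a$-th marginal. Let $Z\subseteq I$ be the set of coordinates drawn from $\mu_a$, and let $E_Z$ average over these coordinates.

Given $Z$, the string $x_a$ is uniform, and its restriction to $Z$ is independent of all the other data. So for any function $u$ and any bounded function $G$ of $(x_b)_{b\ne a}$,
$$|\mathbb E\,u(x_a)G|^2\le\mathbb E_Z\|E_Zu\|^2=\sum_\chi|\hat u(\chi)|^2(1-\eta_s)^{d(\chi)}.$$
Take $u=g_a-T_{\eta_{s-1}}g_a$, and write $p_s=(1-\eta_s)^{d(\chi)}$. By (1), the coefficient of $|\hat g_a(\chi)|^2$ is at most
$$(1-p_{s-1})p_s=(p_s-p_{s-1})+p_{s-1}(1-p_s)\le(p_s-p_{s-1})+\eta_s/\eta_{s-1}.$$
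Its average over $s$ is at most $1/N+\gamma^2=2\gamma^2$. Hence replacing the $g_a$ by $T_{\eta_{s-1}}g_a$, one at a time, costs at most $\sqrt2k\gamma$ on average over $s$.

**Removing the perturbation.** Draw $x\sim U^{\otimes I}$. Obtain $x'\sim\nu_s^{\otimes I}$ by replacing each coordinate, with probability $\kappa_s$, by a fresh sample from $\nu$. Then $x'_a$ is obtained from the uniform string $x_a$ by ordinary resampling at rate $\kappa_s$. With $\eta=\eta_{s-1}$, (1) gives
$$\mathbb E|T_\eta g_a(x_a)-T_\eta g_a(x_a')|^2=2\sum_\chi|\hat g_a(\chi)|^2(1-\eta)^{2d(\chi)}\big(1-(1-\kappa_s)^{d(\chi)}\big)\le\frac{2\kappa_s}{\eta}=2\gamma^2.$$
So this step also costs at most $\sqrt2k\gamma$. ∎

## 5. The reduction

Translating $P$ only changes the shifts in the constraints. We may therefore assume that $P$ contains a pairwise independent subspace $C$. By (a), we may replace $C$ by $C+\mathbb F\mathbf 1$. Thus $\mathbf 1\in C\subseteq P$.

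### 5.1 Parameters

Choose an integer $1/\gamma\ge2$ with $(3k+3)q^k\gamma\le\varepsilon$. Choose $L$ with $2c_k/L\le\gamma^{2^{k-1}}$. Put
$$N=\gamma^{-2},\qquad K=k(L+1)^k,\qquad M=K\gamma^{-2},\qquad\rho_0=1.$$
For $n=1,\dots,M$ in turn, let $\mathcal L_n$ be the instance that Lemma 4 produces from the input formula, with parameters $L$ and
$$\delta_n=\rho_{n-1}^3/L^2.$$
Let $R_n$ be its alphabet bound, and set
$$B_n=k^nR_1\cdots R_n,\qquad\theta_n=\frac{q^{-kB_n}}k,\qquad\eta_{n,s}=(\theta_n\gamma^2)^s,\qquad\rho_n=\min\Big\{\rho_{n-1},\ \frac{\gamma\,\eta_{n,N}}{B_n}\Big\}.$$
All these numbers depend only on $k,q,\varepsilon$.

### 5.2 Variables

Take the complete $k$-ary tree whose leaves have height $1$ and whose root has height $M+1$. A leaf is *below* a node if it is that node or a descendant of it.

A *configuration* $V$ assigns to each non-root node $w$ a vertex $V(w)$, from any layer, of $\mathcal L_{\mathrm{height}(w)}$.

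An *entry* of $V$ consists of a leaf $\lambda$ together with a label for $V(w)$ at each non-root node $w$ on the branch from the root to $\lambda$. A *table* $x$ for $V$ assigns an element of $\mathbb F$ to each entry. Let $1_\lambda$ be the indicator table of the entries belonging to $\lambda$.

An assignment specifies a value $f_V(x)\in\mathbb F$ for every $V$ and $x$, subject to the folding condition
$$f_V(x+\beta1_\lambda)=f_V(x)+\beta\qquad\text{for every leaf $\lambda$ and every }\beta\in\mathbb F. \tag{5}$$
As usual, we enforce (5) by using one variable for each $V$ and each coset of the span of the linearly independent tables $1_\lambda$. Every $f_V(x)$ is then a variable plus a shift.

### 5.3 Constraints

A random constraint is generated as follows.

1. Choose uniformly a level $n\in[M]$, a scale $s\in[N]$, and a node $j$ of height $n+1$. Let $j_1,\dots,j_k$ be its children.

2. Define configurations $V_1,\dots,V_k$. Independently at each non-root node $w$, choose a uniform path $(v_0,\dots,v_L)$ of $\mathcal L_{\mathrm{height}(w)}$.
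   - If $w$ is not a child of $j$, choose $t\in\{0,\dots,L\}$ uniformly and set $V_a(w)=v_t$ for all $a$.
   - If $w=j_b$, choose $t_b\in[L]$ uniformly. Set $V_b(w)=v_{t_b}$, and set $V_a(w)=v_0$ for $a\ne b$.

3. On leaves not below $j$, the $k$ configurations have the same entries. Give the tables $x_1,\dots,x_k$ the same uniformly random values there.

4. Group the remaining entries by their *prefix*, meaning their labels at the non-root nodes of the branch from the root to $j$, including $j$. The set $I$ of prefixes is the same for all $V_a$. (If $j$ is the root, there is one empty prefix.) The part of $x_a$ with a given prefix is a *block*. It lies in a space $W_a$ of dimension at most $B_n$ that does not depend on the prefix. Independently for each prefix, draw the $k$-tuple of blocks from
$$(1-\kappa)U+\kappa\nu,\qquad\kappa=\eta_{n,s}/\theta_n,$$
where $U$ and $\nu$ are defined below.

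5. Output the constraint with answer vector $(f_{V_1}(x_1),\dots,f_{V_k}(x_k))$.

In the next two definitions, $x_a$ denotes a single block.

**The linear distribution $U$.** Independently for each $b\in[k]$, fill in the leaves below $j_b$ as follows. On these leaves, the blocks $x_a$ with $a\ne b$ have a common set of entries. Applying $\pi_{0,t_b}$ to the label at $j_b$ sends each such entry $p$ to an entry $\pi p$ of $x_b$. Choose the values of $x_b$ uniformly, choose independent uniform $z(p)\in C_b$, and set
$$x_a(p)=x_b(\pi p)+z_a(p)\qquad(a\ne b). \tag{6}$$
By pairwise independence each $z_a(p)$ is uniform, so $U$ has uniform marginals. Also, $U$ is a linear image of a uniform distribution. It is therefore uniform on a subspace, which has size at most $q^{kB_n}$.

**The perturbed distribution $\nu$.** Let $\lambda_0$ be the first leaf below $j$. Write $[\beta]$ for a block that equals $\beta$ on the entries of $\lambda_0$ and is $0$ elsewhere. With $\beta\in\mathbb F$ uniform, define the following distributions.

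- Under $\Delta$, all $k$ blocks equal $[\beta]$.
- Under $\mu_a$, we have $x_b=[\zeta^a_b+\beta]$ for $b\ne a$, while $x_a$ is uniform and independent of them.

With $\theta=\theta_n$, put
$$\nu=(1-\theta)U+\theta\sum_{a=1}^k\mu_a-(k-1)\theta\Delta.$$
The support of $\Delta$ lies in that of $U$, so $U\ge q^{-kB_n}\Delta=k\theta\Delta$. Since $k\theta\le1$, it follows that $(1-\theta)U\ge(k-1)\theta\Delta$. Thus $\nu\ge\theta\sum_a\mu_a$. Its total mass is $1$, so $\nu$ is a probability distribution.

For $a\ne b$, the $b$-th marginals of $\mu_a$ and $\Delta$ agree. These $k-1$ terms cancel in the $b$-th marginal of $\nu$, which is therefore uniform. So $U$ and $\nu$ satisfy the hypotheses of Lemma 8.

**Size.** The tree and the tables have constant size, and there are polynomially many configurations. The procedure samples a constant number of uniform paths. All its other choices have rational probabilities with a constant common denominator. So an unweighted multiset of constraints can be listed in polynomial time. The configurations $V_1,\dots,V_k$ are distinct, so each constraint has $k$ distinct variables.

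### 5.4 Completeness

Suppose the formula is satisfiable, and fix a satisfying labeling of every $\mathcal L_n$. For each $V$ and $\lambda$, these labelings select one entry $p_{V,\lambda}$. Define
$$f_V(x)=\sum_\lambda x(p_{V,\lambda}).$$
This assignment satisfies (5).

Consider any constraint. The leaves not below $j$ contribute a multiple of $\mathbf 1$ to the answer vector. All selected entries below $j$, in all $k$ tables, have the same prefix. They are therefore read from a single $k$-tuple of blocks, which lies in the support of $U$ or of some $\mu_a$.

- In the first case, (6) and the consistency of the labeling show that each leaf below $j_b$ contributes a vector $x_b(\pi p)\mathbf 1+z(p)\in C$. The total contribution lies in $C$.
- In the second case, the total contribution lies in $\zeta^a+\beta\mathbf 1+\mathbb F\mathbf e_a$.

In both cases the answer vector lies in $P$, by (a)–(c).

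## 6. Soundness

Suppose the formula is unsatisfiable, and fix an assignment. Let $\psi_1,\dots,\psi_k$ be additive characters of $\mathbb F$, with $\psi_i$ nontrivial for some fixed $i$. Put $g_{a,V}=\psi_a\circ f_V$. We show that
$$\Big|\mathbb E\prod_ag_{a,V_a}(x_a)\Big|\le(3k+3)\gamma. \tag{7}$$
This bounds every nontrivial Fourier coefficient of the distribution of the answer vector. Its distance from uniform is then at most $q^k(3k+3)\gamma\le\varepsilon$, as Theorem 1 requires.

### 6.1 Passing to the linear experiment

The *linear experiment* is the procedure of Section 5.3 with every tuple of blocks drawn from $U$. Write $\mathbb E'$ for expectation in this experiment. Let $T$ resample each block below $j$ with probability $\eta_{n,s-1}$.

Condition on $n$, $j$ and the outcomes of steps 2 and 3, and apply Lemma 8. It shows that the expectation in (7) is within $3k\gamma$ of
$$\mathbb E'\prod_a(Tg_{a,V_a})(x_a). \tag{8}$$

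For the analysis only, choose a uniform leaf $\lambda$ below $j_i$. For $0\le m\le M$, let $S_m$ resample each individual entry of $\lambda$ with probability $\rho_m$. The operators $T$ and $S_m$ are Fourier multipliers, so they commute. Split $g=g_{i,V_i}$ as
$$g=(1-S_n)g+(S_n-S_{n-1})g+S_{n-1}g.$$
This splits (8) into a *high*, a *middle* and a *low* term. We bound each by $\gamma$.

Given $\lambda$ and the choices in steps 1 and 2, the table $x_i$ is uniform, and the other factors in (8) are bounded. So for the high and middle terms it suffices to bound the expected norm of the $i$-th factor.

### 6.2 The high term

Suppose a character is nontrivial on $d$ blocks and on $d'$ entries of $\lambda$. Then $d'\le B_nd$. By (1), the operator $T(1-S_n)$ multiplies this character by
$$(1-\eta_{n,s-1})^d\big(1-(1-\rho_n)^{d'}\big)\le\frac{\rho_nB_n}{\eta_{n,s-1}}\le\gamma.$$
Hence $\|T(1-S_n)g\|\le\gamma$.

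### 6.3 The middle term

For any configuration $V$ and leaf $\lambda$, put $m_n(V,\lambda)=\|(S_n-S_{n-1})g_{i,V}\|^2$. For each $d'$, the sequence $(1-\rho_n)^{d'}$ is nondecreasing in $n$ and lies in $[0,1]$. So its squared increments sum to at most $1$, and Parseval gives
$$\sum_{n=1}^Mm_n(V,\lambda)\le1. \tag{9}$$

Define a reference distribution $\Omega$ on pairs $(V,\lambda)$, not depending on $n$. Under $\Omega$ the leaf is uniform. Independently at each non-root node, $V(w)$ is the vertex of a uniform path at a uniform layer in $\{0,\dots,L\}$.

Conditioned on $n$, the law of $(V_i,\lambda)$ is pointwise at most $K\Omega$. To see this, note the following.

- Each leaf has probability at most $k$ times its uniform probability.
- Together, $\lambda$ and $n$ determine $j$.
- Given $j$, the vertices $V_i(w)$ are independent, and they have the reference law except at the $k$ children of $j$.
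- At each child, the density with respect to the reference law is at most $L+1$.

Since $T$ is a contraction, (9) bounds the middle term by
$$\big(\mathbb E\,m_n(V_i,\lambda)\big)^{1/2}\le\Big(\frac KM\,\mathbb E_\Omega\sum_nm_n(V,\lambda)\Big)^{1/2}\le\sqrt{K/M}=\gamma.$$

### 6.4 The low term

Condition on the following data:

- $n,s,j,\lambda$;
- the choices in step 2 at all nodes other than $j_i$;
- the values of all $k$ tables on the leaves not below $j_i$.

In the linear experiment, the path at $j_i$ and the layer $t=t_i$ remain uniform and independent after this conditioning.

Let $X$ be the set of entries of leaves below $j_i$, with the label at $j_i$ omitted. Let $Q\subseteq X$ consist of those belonging to $\lambda$. The unfixed part of $x_i$ is a uniform table $y\in\mathbb F^{X\times\Sigma_t}$. By (6), the unfixed part of $x_a$ for $a\ne i$ is $y\circ\pi_{0,t}+z_a$, with $z$ uniform in $C_i^{X\times\Sigma_0}$. This is exactly the distribution in Proposition 5, for the instance $\mathcal L_n$.

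For $a\ne i$, the configuration $V_a$ is now determined by $v=V_a(j_i)\in\mathcal V_0$. Let $\varphi_{a,v}$ be $Tg_{a,V_a}$ with the fixed values substituted. Similarly, $V_i$ is determined by $u=V_i(j_i)$. Let $h_u$ be $S_{n-1}Tg_{i,V_i}$ with the fixed values substituted. These functions are bounded. They depend on the path and on $t$ only through $v$ and $u$ respectively.

By (5) and the nontriviality of $\psi_i$, averaging $g_{i,V_i}$ over the entries of $\lambda$ gives zero. This averaging commutes with $T$, with $S_{n-1}$, and with the substitution. So hypothesis (i) holds. The operator $S_{n-1}$ also commutes with the substitution, so (2) gives hypothesis (ii) with $D=1/\rho_{n-1}$.

We have $\sqrt{D^3\delta_n}=1/L$. Proposition 5 therefore bounds the conditional expectation by $(2c_k/L)^{1/2^{k-1}}\le\gamma$. Averaging over the conditioning bounds the low term by $\gamma$.

The three bounds prove (7), and hence Theorem 1. ∎

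## 7. Proofs of the corollaries

*Proof of Corollary 2.* Let $r=\lceil\log_qk\rceil$, and choose distinct $\xi_1,\dots,\xi_k\in\mathbb F^r$. The subspace
$$C=\{(\beta+\langle u,\xi_a\rangle)_{a\in[k]}:\beta\in\mathbb F,\ u\in\mathbb F^r\}$$
contains $\mathbf 1$. It is pairwise independent, because an affine function can take any prescribed values at two distinct points. Hence
$$P=C\cup\bigcup_{a=1}^k(\mathbb F\mathbf 1+\mathbb F\mathbf e_a)$$
satisfies (a)–(c). Its size is at most $q^{r+1}+kq(q-1)<2kq^2$. For $q=2$ it is at most $2^{r+1}+2k\le6k-4$. Apply Theorem 1. ∎

*Proof of Corollary 3.* Let $P\subseteq\mathbb F_2^k$ be uniformly random, and put $P'=P\cap(P+\mathbf 1)$. It suffices to show that $P'$ satisfies (a)–(c) with the stated probability. Condition (a) always holds.

For (c), fix $a$. Each of the $2^{k-2}$ cosets of $\mathrm{span}(\mathbf 1,\mathbf e_a)$ lies in $P'$ independently with probability $1/16$. So (c) fails with probability at most $k(15/16)^{2^{k-2}}$.

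For (b) we use the second moment method, as in [H2]. Put $m=k-1$ and $Q=\{x\in\mathbb F_2^m:(x,0)\in P'\}$. The set $Q$ contains each point independently with probability $1/4$. If $Q$ contains a coset of a pairwise independent subspace $C'$, then $P'$ contains a coset of $(C'\times\{0\})+\mathbb F_2\mathbf 1$, which is also pairwise independent.

Let $r=\lceil\log_2k\rceil$, so that $2^{r-1}\le m<2^r$. Choose distinct nonzero $\xi_1,\dots,\xi_m\in\mathbb F_2^r$ and a vector $\beta\in\mathbb F_2^m$ uniformly. Put $A(u)=(\langle\xi_a,u\rangle+\beta_a)_a$. There are too many $\xi_a$ to lie in a hyperplane, so $A$ is injective. Its image is a coset of a pairwise independent subspace.

Let $Y=\Pr_A[\mathrm{im}\,A\subseteq Q]$. For an independent copy $A'$ of $A$,
$$\frac{\mathbb EY^2}{(\mathbb EY)^2}=\mathbb E\,4^{|\mathrm{im}A\,\cap\,\mathrm{im}A'|}.$$

Fix $A$. A nonempty intersection is an affine space of some dimension $d\le r$. In that case $A'(u_l)=A(u'_l)$ for some affinely independent $u_0,\dots,u_d$ and some $u'_0,\dots,u'_d$. There are at most $2^{2r(r+1)}$ choices of these points.

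For each choice, the equations impose $d$ independent linear conditions on each vector $\xi'_a$ defining $A'$, and they then determine its shift $\beta'$. The number of possible tuples $(\xi'_a)$ is
$$(2^r-1)(2^r-2)\cdots(2^r-m)\ge\big((2^r-1)/e\big)^m\ge2^{(r-2)m}.$$
So the intersection has dimension $d$ with probability at most
$$2^{2r(r+1)}\,2^{-m}\min\{1,2^{(2-d)m}\}.$$
For $d<6$, the weight $4^{2^d}$ is bounded by an absolute constant. For $d\ge6$, it is at most $4^{2m}\le2^{(d-2)m}$. Summing over $d$ gives
$$\mathbb EY^2/(\mathbb EY)^2\le1+2^{-k+O(\log^2k)}.$$
By Chebyshev's inequality, $\Pr[Y=0]\le2^{-k+O(\log^2k)}$. ∎
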